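\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Oh}{\widehat{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}

\title{Faster Reachability and Shortest Paths in the \\ Broadcast CONGEST Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study directed single-source reachability and exact single-source shortest paths in networks of polynomially large diameter $D$. The best known bound for both problems is $\tilde{O}(\sqrt{n}+D+n^{2/5+o(1)}D^{2/5})$ rounds, which is essentially optimal for $D\le n^{1/4}$ and for $D\ge n^{2/3}$.

We improve this bound by a polynomial factor throughout the remaining range. For $D=n^{\delta}$ with $1/4<\delta<2/3$, our randomized Broadcast CONGEST algorithm has exponent arbitrarily close to $\frac{2}{9}(3+\delta-\sqrt{6\delta-8\delta^2}\,)$. For $D=\sqrt{n}$ the exponent drops from $3/5$ to $5/9$.

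The improvement comes from a new trade-off between rounds and communication. Exact distances from a source in a directed graph on $k$ vertices can be computed on a shared blackboard with $O(k^{\alpha})$ rounds and $O(k^{1+\beta})$ words whenever $\alpha,\beta>0$ and $\sqrt{2\alpha}+\sqrt{\beta}>1$. The known hopset constructions need $2\alpha+\beta>1$.
\end{abstract}

\section{Introduction}

Which vertices can be reached from a given source, and at what distance? We ask how many rounds a network needs in order to answer these two questions about itself.

In the CONGEST model \cite{Peleg}, the $n$ vertices of a connected network have unique identifiers and unlimited computational power. In every synchronous round, each of them may send one word of $O(\log n)$ bits over each of its links. In the Broadcast CONGEST model, it must send the same word over all of them. We write $D$ for the diameter of the network.

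The input is a directed graph whose underlying graph is the network, with polynomially bounded non-negative integer lengths, and a source vertex. Every vertex knows its incident edges, and links carry messages in both directions. The single-source reachability (SSR) problem asks every vertex to decide whether the source reaches it. The single-source shortest path (SSSP) problem asks for its exact distance from the source.

\subparagraph{Related Work}

Both problems require $\tilde{\Omega}(\sqrt{n}+D)$ rounds \cite{DasSarma}. Chechik and Mukhtar \cite{CM19} proved that in the Broadcast CONGEST model $\tilde{\Omega}(\sqrt{n}\,)$ rounds are needed already for $D=2$, which settles SSR for all small diameters. For approximate distances in undirected graphs, $\tilde{O}(\sqrt{n}+D)$ rounds suffice for every $D$ \cite{Becker}. For directed graphs, and for exact distances, the dependence on $D$ has been the subject of a long sequence of papers.

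Following \cite{Nan14}, SSR was solved in $\tilde{O}(\sqrt{n}D^{1/4}+D)$ rounds \cite{GU15} and then in $\tilde{O}(\sqrt{n}+n^{1/3+o(1)}D^{2/3})$ rounds \cite{JLS19}. Exact SSSP reached the first of these bounds through \cite{Elkin,GL18,FN18,CM20}. Cao, Fineman and Russell \cite{CFR21} obtained
\[
\tilde{O}\big(\sqrt{n}+D+n^{2/5+o(1)}D^{2/5}\big)
\]
for SSR and approximate SSSP. Rozho\v{n} et al.\ \cite{RHMGZ} and Cao and Fineman \cite{CF23} extended it to exact SSSP. To our knowledge, this is the best previous bound for either problem, even without the broadcast restriction.

\subparagraph{Our Results}

Define
\[
t(\delta)=\begin{cases}
1/2 & \text{if } \delta\le 1/4,\\[2pt]
\frac{2}{9}\big(3+\delta-\sqrt{6\delta-8\delta^2}\,\big) & \text{if } 1/4\le\delta\le 2/3,\\[2pt]
\delta & \text{if } \delta\ge 2/3.
\end{cases}
\]
Our main result (Corollary \ref{cor:main}) is that \emph{for every fixed $\eta>0$, SSR and exact SSSP in directed graphs can be solved with high probability in $O(n^{t(\delta)+\eta})$ rounds of the Broadcast CONGEST model, where $D=n^{\delta}$.} This is a polynomial improvement for every $\delta$ strictly between $1/4$ and $2/3$. The table lists some of the exponents.

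\begin{center}
\begin{tabular}{l|cccccc}
$\delta$ & $1/4$ & $1/3$ & $2/5$ & $1/2$ & $3/5$ & $2/3$\\ \hline
previous upper bound & 0.500 & 0.533 & 0.560 & 0.600 & 0.640 & 0.667\\
new upper bound & 0.500 & 0.506 & 0.520 & 0.556 & 0.611 & 0.667\\
exponent of $\sqrt{n}+D$ & 0.500 & 0.500 & 0.500 & 0.500 & 0.600 & 0.667
\end{tabular}
\end{center}

We do not close the gap to $\sqrt{n}+D$. Its largest value falls from $n^{1/10}$ to $n^{1/18}$. For $\delta$ at distance $\zeta$ from either end of the range, its exponent falls from $\Theta(\zeta)$ to $O(\zeta^2)$.

Like its predecessors, our algorithm samples a skeleton of $k$ vertices and solves the problem on the skeleton by global broadcasts. A round of broadcasts with $M$ words costs $O(M+D)$ rounds, so both the number of rounds and the total number of words matter. The hopsets of \cite{JLS19,CFR20} allow $k^{\alpha}$ rounds and $k^{1+\beta}$ words when $2\alpha+\beta>1$. We relax this condition to $\sqrt{2\alpha}+\sqrt{\beta}>1$ (Corollary \ref{cor:board}). For example, $k^{5/4}$ words now give about $k^{1/8}$ rounds instead of $k^{3/8}$.

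The new step is easiest to describe for reachability. Suppose that the ancestors and descendants of a random $1/Y$ fraction of the vertices, the pivots, are known. When a search starts, it gets for free everything below a pivot that it reaches. What remains is thin, in the sense that few vertices lie between the search and any remaining vertex. Now count, for every vertex, the remaining members of a second sample that lie below it. This count can halve only $O(\log n)$ times along a path, and a vertex ahead of the search has only $O(Y)$ remaining descendants with a similar count. The search therefore faces subproblems of size $O(Y)$, although they cannot be identified before it arrives.

This leaves two tasks. The searches from the pivots must be run in advance, and each has a smaller budget of words. The subproblems must be solved on demand, and each has a smaller budget of rounds. We solve both recursively, and the square roots come from balancing the two branches.

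\subparagraph{Further Related Work}

The closest recent result is the $n^{1/3+o(1)}$-pass semi-streaming algorithm of Hoppenworth, Li, Mahabadi and Tarnawski \cite{HLMT}. Building on \cite{CFR20,ABGS}, they represent a hopset by a few shortcuts and many small blocks, and they search a block while ignoring the vertices already reached. Section \ref{sec:cut} uses the same kind of representation. Their search reads about as many edges per vertex as the block has vertices, which corresponds to the old trade-off. Section \ref{sec:removal} is what avoids this cost.

Kogan and Parter \cite{KP22} found shortcut sets that are better than those of \cite{JLS19}, and Bodwin and Samborska \cite{BS26} study the communication needed to build them. Even if it were enough to write such a set down, a breadth-first search through it would give only the condition $3\alpha+\beta>1$. This is more restrictive than ours whenever $\alpha<8\beta$.

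\section{Preliminaries}\label{sec:prelim}

We write $w(u,v)$ for the length of an edge and $d(u,v)$ for distance. Lengths are assumed to be positive multiples of $1/\poly(n)$ that are at most $\poly(n)$. Zero lengths are removed by multiplying all lengths by $n$ and adding $1$. The notation $\Oh(\cdot)$ hides factors of $2^{O(\sqrt{\log n})}$, and w.h.p.\ means with probability $1-n^{-c}$ for a constant $c$ of our choice. All recursions between lemmas have constant depth, and hidden constants may depend on this depth.

For every pair of vertices we fix a \emph{canonical} shortest path, so that subpaths of canonical paths are canonical. To \emph{split} a path into \emph{pieces} is to delete some of its edges. Given a family of vertex sets called \emph{cells}, a path is \emph{$K$-covered} if it can be split into at most $K$ pieces, each of which is a single vertex or lies inside a cell.

An \emph{$s$-sample} contains every vertex independently with probability $\min\{1,c\log n/s\}$. Consider polynomially many sets that do not depend on the sample. W.h.p., each such set $U$ contains $O((1+|U|/s)\log n)$ sampled vertices, and it contains at least $i$ of them if $|U|\ge i\lceil s\rceil$.

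In the \emph{blackboard model}, every vertex of a graph knows its incident edges, and in each round it may write any number of words on a board that all vertices read. Anything determined by the board is \emph{public}. Random choices are written on the board by the vertices that make them. We count rounds and words, where words \emph{per vertex} means the total divided by the number of vertices. Several protocols can run in the same rounds.

An \emph{instance} is a graph with an offset $0\le o(v)\le W$ at every vertex. Its solution is $d_o(v)=\min_u(o(u)+d(u,v))$. SSSP is the case in which the source has offset $0$ and all other offsets are large. An \emph{$\eps$-estimate} gives every $v$ a value between $d_o(v)$ and $d_o(v)+\eps W$. The following reduction is due to Rozho\v{n} et al.\ \cite{RHMGZ} and uses the scaling of Klein and Subramanian \cite{KS97}. We include a proof of the form that we need.

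\begin{lemma}\label{lem:exact}
An instance can be solved exactly by computing $O(\log^2 n)$ $\eps$-estimates with $\eps=\Theta(1/\log n)$. Each of them is for an instance on a subgraph, in which the presence and length of an edge are determined by its original length and by $O(1)$ words held by its endpoints.
\end{lemma}

\begin{proof}
Let $J=\Theta(\log n)$ be large enough. Call $\varphi$ \emph{$(\lambda,\zeta)$-smooth} if $\varphi(v)\le\varphi(u)+\lambda d(u,v)+\zeta$ for all $u,v$. We maintain such a function with $d_o\le\varphi\le o$, starting from $\varphi=o$, $\lambda=1$ and $\zeta=W$. Each of $J$ iterations raises $\lambda$ to $\lambda'=\lambda+1/J$ and halves $\zeta$.

Put $\Phi(v)=\min_u(\varphi(u)+\lambda' d(u,v))$, and let $x$ lie on a path that starts at $u$ and attains this minimum. Then
\[
\varphi(u)+\lambda' d(u,x)=\Phi(x)\le\varphi(x)\le\varphi(u)+\lambda d(u,x)+\zeta,
\]
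so $d(u,x)\le J\zeta$ and $0\le\varphi(x)-\varphi(u)\le 3J\zeta$. Partition the vertices by their values of $\varphi$ into intervals of length $8J\zeta$, and do so again with the intervals shifted by $4J\zeta$. The path lies in one part of one of the two partitions. For each partition, delete the edges between parts, multiply the lengths by $\lambda'$, and use as offset the value of $\varphi$ minus the left end of its interval. Estimates for these two instances with $\eps=1/(16J)$ yield a function $\varphi'\le\varphi$ with $\Phi\le\varphi'\le\Phi+\zeta/2$. This function is $(\lambda',\zeta/2)$-smooth.

At the end $\zeta$ is below every length, so $\varphi(v)-\varphi(u)\le 3w(u,v)$ on every edge. Subtract $(\varphi(v)-\varphi(u))/8$ from $w(u,v)$, and subtract $\varphi/8$ from the offsets. Every length keeps at least half of its value, and the new solution is $d_o-\varphi/8\le\frac78 d_o$. After $O(\log n)$ repetitions, the original solution is recovered by rounding. Throughout, a fixed precision of $1/\poly(n)$ is enough.
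\end{proof}

Section \ref{sec:floods} defines the search primitive on which our recursion operates, and Section \ref{sec:partition} provides a partitioning tool. Sections \ref{sec:cut} and \ref{sec:removal} give two ways of turning implementations of the primitive into new ones. Section \ref{sec:final} combines them and returns to the Broadcast CONGEST model. Until then we work on the blackboard.

\section{Floods}\label{sec:floods}

In this section we define an approximate search that accepts new sources while it runs. A \emph{flood} with \emph{resolution} $\Delta$ and \emph{accuracy} $\eps$ proceeds in steps, each covering the next $\Delta$ units of time. At the beginning of a step the caller \emph{injects} a public set of vertices, and those that have no time yet receive the current time. During the step, the flood publicly gives times within that step to further vertices. Every vertex $v$ receives at most one time $\tau(v)$. We require the following.
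\begin{itemize}
\item[--] \emph{Soundness.} If $v$ has a time, then some $s$ was injected at a time $t$ with $t+d(s,v)\le\tau(v)$.
\item[--] \emph{Speed.} For all $u$ and $v$, we have $\tau(v)\le\tau(u)+(1+\eps)d(u,v)+\Delta$, provided that the flood runs that long.
\end{itemize}
We take $\Delta$ and $\eps\le1/4$ to be powers of two with $1/\eps=\Oh(1)$. Floods last at most $\poly(n)$ steps.

An \emph{$(X;B,F;R_0,R)$-scheme} is a protocol for graphs with $O(X)$ vertices. Given $\Delta$ and $\eps$, it preprocesses the graph in $\Oh(R_0)$ rounds with $\Oh(B)$ words per vertex. It then supports any polynomial number of floods. Each flood takes $\Oh(R)$ rounds per step and $\Oh(F)$ words per vertex \emph{over its entire duration}. All five parameters are between $1$ and $\poly(n)$.

Callers will choose their injections according to earlier outputs, so we must control what the outputs reveal. The random bits of a scheme are divided into \emph{open} and \emph{hidden} bits. Both kinds appear on the board. The open bits alone determine an \emph{ideal flood}, which specifies the output of each step as a function of the injections so far. W.h.p., the open bits must have these two properties.
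\begin{enumerate}
\item The ideal flood has soundness and speed for every sequence of injections.
\item For any polynomially many sequences that do not depend on the hidden bits, w.h.p.\ the protocol produces the ideal outputs within the stated costs.
\end{enumerate}
Our callers use only the outputs of a scheme. In an ideal execution their injections do not depend on its hidden bits, and so the second property applies to them.

There is a trivial \emph{$(X;X,1;1,1)$-scheme}. All edges are written on the board, after which everybody can simulate floods exactly. In the other direction, a scheme yields exact distances.

\begin{corollary}\label{cor:solver}
Given an $(X;B,F;R_0,R)$-scheme, an instance with $O(X)$ vertices can be solved exactly, w.h.p., in $\Oh(R_0+R)$ rounds with $\Oh(B+F)$ words per vertex.
\end{corollary}

\begin{proof}
To get an $\eps$-estimate, run a flood with resolution at most $\eps W/4$ and accuracy at most $\eps/4$ for $O(1/\eps)$ steps. Inject each vertex at the first step boundary that is not below its offset. Now apply Lemma \ref{lem:exact}, with fresh preprocessing for every estimate.
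\end{proof}

\section{Partitioning Graphs with Small Balls}\label{sec:partition}

Both of our main constructions produce large graphs in which all small balls contain few vertices. The next lemma breaks such a graph into small ones. It uses the exponential shifts of Miller, Peng and Xu \cite{MPX}.

\begin{lemma}\label{lem:partition}
Suppose that there is an $(X;B,F;R_0,R)$-scheme. Let $G$ be a graph on $\poly(n)$ vertices in which every vertex $u$ has $O(X)$ vertices $v$ with $d(u,v)\le r$. In $\Oh(R_0+R)$ rounds and with $\Oh(B+F)$ words per vertex, we can w.h.p.\ compute cells of size $O(X)$ such that every vertex is in $O(\log n)$ cells, and any fixed path of length at most $r$ is w.h.p.\ $O(\log n)$-covered. The cells are determined by random shifts, and not by the bits of the scheme.
\end{lemma}

\begin{proof}
Let $\sigma=r/(c\log n)$ for a large constant $c$. Every vertex $z$ draws an exponential random variable $E_z$ of mean $1$, and w.h.p.\ $|\sigma\ln E_z|\le r/2$ for all $z$. The \emph{center} of $v$ is the vertex $z$ that minimizes $\sigma\ln E_z+d(z,v)$. Comparing with $z=v$ shows that $d(z,v)\le r$. Hence the vertices with a common center form a cell of size $O(X)$.

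Put $a_z(v)=e^{-d(z,v)/\sigma}$ and $N(v)=\sum_z a_z(v)$, so that the center of $v$ minimizes $E_z/a_z(v)$. For an edge $(u,v)$ of length $w$ we have $a_z(v)\ge e^{-w/\sigma}a_z(u)$. A vertex $z$ with $a_z(u)>0$ is the center of both endpoints with probability
\[
\Big(\sum_{z'}\max\Big\{\frac{a_{z'}(u)}{a_z(u)},\frac{a_{z'}(v)}{a_z(v)}\Big\}\Big)^{-1}\ \ge\ \frac{e^{-w/\sigma}a_z(u)}{N(v)}.
\]
Summing over $z$, the two centers differ with probability at most $w/\sigma+\ln N(v)-\ln N(u)$. Along a path of length at most $r$, these bounds add up to $O(\log n)$, because $1\le N(v)\le\poly(n)$. By Markov's inequality, the cells of $O(\log n)$ independent partitions are as required.

We compute such families for the radii $\dots,r/4,r/2,r$ in turn, starting below the smallest length, where no cells are needed. Given the family for $r/2$, every canonical path of length at most $r$ is $O(\log n)$-covered. Give $z$ the offset $r+\sigma\ln E_z$, rounded to a precision of $1/\poly(n)$ and with the identifier of $z$ appended as lower digits. W.h.p.\ the rounding changes no center. Then repeat the following $O(\log n)$ times: solve the instance exactly inside every cell by Corollary \ref{cor:solver}, and relax all edges once. This finds all centers.
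\end{proof}

\section{Larger Graphs at the Cost of More Rounds}\label{sec:cut}

In this section we multiply the size of the graph by $\kappa^2$ and the duration of a step by $\kappa$. This exchange rate, and the counting argument behind it, come from \cite{Fineman,JLS19,CFR20}. The representation by pivots and cells is that of \cite{HLMT}. We need a version in which the cells are accessed only through an arbitrary scheme, including during the construction itself.

\begin{lemma}\label{lem:cut}
For every $1\le\kappa\le\poly(n)$, an $(X;B,F;R_0,R)$-scheme yields a $(\kappa^2X;\,B+\kappa^2F,\,F;\,R_0+\kappa R,\,\kappa R)$-scheme.
\end{lemma}

We first prove the counting claim. Fix $\gamma>0$ and a cap $\theta$. A vertex $z$ \emph{separates} two vertices if one of the functions $\min\{d(z,\cdot),\theta\}$ and $\min\{d(\cdot,z),\theta\}$ differs on them by at least $2\gamma$.

\begin{claim}\label{cl:count}
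Let $P$ be a path of length $\ell$ from $u$ to $v$, and suppose that $\theta\ge\ell+r+4\gamma$. Let $N$ be a set in which every $b$ has an anchor $x_b$ on $P$ such that $d(x_b,b)\le r$ and at most $s$ vertices of $N$ separate $b$ from $x_b$. Then all but at most $2s+1$ vertices $b\in N$ satisfy
\[
d(u,b)+d(b,v)\le\ell+2r+4\gamma.
\]
The same holds if $d(b,x_b)\le r$ is assumed instead of $d(x_b,b)\le r$.
\end{claim}

\begin{proof}
Take distinct $b,b'\in N$, where $x_{b'}$ comes $\ell'\ge0$ after $x_b$ along $P$. Then $d(x_b,b')\le\ell'+r$. If $b'$ does not separate $b$ from $x_b$, we get $d(b,b')<\ell'+r+2\gamma$. If in addition $b$ does not separate $b'$ from $x_{b'}$, we get $d(b,x_{b'})<\ell'+r+4\gamma$, and so $b$ satisfies the inequality. Thus, if $m$ vertices violate it, every pair of them accounts for a separation. This gives $\binom m2\le ms$. The last statement follows by reversing all edges.
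\end{proof}

\paragraph{The Stages.}
Let the graph have $O(\kappa^2X)$ vertices, and let $\Lambda=2^{\lceil\sqrt{\log n}\rceil}$. The preprocessing has stages, each with a scale $\rho$ and an error $\gamma$. The last stage has $\rho=4\Delta/\eps$ and $\gamma=\Delta/32$. The stage that precedes $(\rho,\gamma)$ has the parameters $\rho_0=\rho/\Lambda$ and $\gamma_0=\gamma/(128\Lambda)$. In the first stage, $\rho$ is below every length. There are $O(\sqrt{\log n}\,)$ stages, so $512\le\rho/\gamma=\Oh(1)$ in all of them. Let $K=\Oh(\kappa)$ be a power of two, common to all stages, that will be fixed at the end.

A stage produces a set $Z$ of $\Oh(\kappa^2)$ pivots that includes all earlier pivots, and cells of size $O(X)$ with $\Oh(1)$ cells per vertex. It also produces public tables $f_z$ and $g_z$ for $z\in Z$. We maintain two invariants.
\begin{itemize}
\item[(T)] We have $f_z(v)\ge d(z,v)$ and $g_z(v)\ge d(v,z)$, with error at most $\gamma$ for distances up to $3\rho$.
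\item[(C)] Every canonical path of length at most $\rho$ is $K$-covered or \emph{bridged}. A path from $u$ to $v$ is bridged if $d(u,z)+d(z,v)\le d(u,v)+14\gamma$ for some $z\in Z$.
\end{itemize}
The first stage needs no pivots and no cells. Every cell is preprocessed by the given scheme, in both orientations, with resolution $\xi=\gamma/K$ and accuracy $\gamma/\rho$.

\paragraph{The Flood of a Stage.}
Time advances in ticks of length $\xi$, and every cell runs its own flood. At the beginning $t$ of a tick, a vertex $v$ without a time receives the time $t$ in any of the following cases: it is injected; the flood of one of its cells has already given it a time; or some previously timed $u$ satisfies $\tau(u)+w(u,v)\le t$ or $\tau(u)+g_z(u)+f_z(v)\le t$ for a pivot $z$. These vertices are injected into the floods of their cells, which then advance by one step. Only the condition on edges is not public, and $v$ announces it with one word. So a tick takes $\Oh(R)$ rounds, and the whole flood takes $\Oh(F)$ words per vertex.

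Soundness follows by induction over the ticks. For an edge $(u,v)$, and for a path of length $\ell$ from $u$ to $v$ inside a cell, we respectively have
\begin{equation}\label{eq:local}
\tau(v)\le\tau(u)+w(u,v)+\xi \qquad\text{and}\qquad \tau(v)\le\tau(u)+(1+\gamma/\rho)\ell+2\xi.
\end{equation}
Thus a $K$-covered path of length at most $\rho$ is crossed with a delay of at most $4\gamma$. By (T), a bridged one is crossed with a delay of at most $17\gamma$. Any canonical path from $u$ to $v$ splits greedily into at most $1+d(u,v)/\rho$ pieces of length at most $\rho$. Hence
\begin{equation}\label{eq:stage}
\tau(v)\le\tau(u)+d(u,v)+18\gamma\,(1+d(u,v)/\rho).
\end{equation}
In the last stage this is the required speed, and a step consists of $\Oh(\kappa)$ ticks. The same construction works in the reversed graph.

\paragraph{Building a Stage.}
The table $f_z$ consists of the times in a flood of the previous stage, in which only $z$ is injected, at time $0$. We stop it at time $4\rho$ and set the missing entries to $\infty$. The table $g_z$ is obtained in the same way in the reversed graph. By (\ref{eq:stage}), the error in (T) is at most $18\gamma_0(1+3\Lambda)\le\gamma$.

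The next claim shows that the tables change slowly along most parts of a path. The \emph{oscillation} of a function on a piece is its maximum minus its minimum there.

\begin{claim}\label{cl:split}
Let $P$ be a canonical path of length at most $\rho$, none of whose subpaths of length at most $\rho_0$ is bridged in the previous stage. Consider $1\le m\le K$ functions of the form $\min\{f_z,\theta\}$ or $\min\{g_z,\theta\}$ with $\theta\le3\rho$. Then $P$ can be split into $O(m\rho/\gamma)$ pieces of length at most $\gamma$, on each of which the $m$ oscillations sum to at most $\gamma/2$.
\end{claim}

\begin{proof}
By (C), the path is $(\Lambda+1)K$-covered by the cells of the previous stage. Let $\xi_0=\gamma_0/K$. For $v$ on $P$, let $p(v)$ be twice its distance from the start, plus $3\xi_0$ for every piece of this cover that precedes its own. Then $p$ is increasing and at most $3\rho$.

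Let $\varphi=\min\{f_z,\theta\}$. If $u$ precedes $v$, then (\ref{eq:local}) gives $\varphi(v)-p(v)\le\varphi(u)-p(u)+2\xi_0$. So $\varphi-p$ is within $2\xi_0$ of its running minimum, which is a monotone function with range $O(\rho)$. For $\varphi=\min\{g_z,\theta\}$, the same holds for $\varphi+p$ along the reversed path.

The $m$ monotone functions and $m$ copies of $p$ have total variation $O(m\rho)$. Split $P$ greedily so that their variation inside each piece is at most $\gamma/4$. The remaining terms contribute at most $2m\xi_0\le2\gamma_0\le\gamma/4$.
\end{proof}

A \emph{grid} for a set of functions adds an independent uniform shift from $[0,\gamma)$ to each of them and rounds down to a multiple of $\gamma$. It partitions the vertices by their vectors of rounded values. A piece as in Claim \ref{cl:split} stays in one part with probability at least $1/2$. We build the cells as follows.
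\begin{enumerate}
\item Add a $\kappa X$-sample $Z_1$ to the pivots. Draw $O(\log n)$ grids for the functions $\min\{f_z,3\rho\}$ and $\min\{g_z,3\rho\}$ with $z\in Z_1$. Their parts are the \emph{classes}.
\item Add an $X$-sample $Z_2$ to the pivots. In each class $C$, draw $O(\log n)$ grids for the functions $\min\{f_z,5\gamma\}$ and $\min\{g_z,5\gamma\}$ with $z\in Z_2\cap C$. Their parts are the \emph{subclasses}.
\item Discard every $v$ that has $f_z(v)+g_z(v)\le8\gamma$ for some $z\in Z_2$. Apply Lemma \ref{lem:partition} with $r=\gamma$ to the graph induced by the remaining vertices of each subclass.
\end{enumerate}

We can now prove Lemma \ref{lem:cut}.

\begin{proof}
By (T), two vertices of one class are not separated by any $z\in Z_1$, with cap $3\rho$. So w.h.p.\ only $O(\kappa X)$ vertices separate them. The classes do not depend on $Z_2$. In the same way, then, two vertices of one subclass of $C$ are separated by only $O(X)$ vertices of $C$, with cap $5\gamma$.

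We first check that Lemma \ref{lem:partition} applies. Let $v$ be a vertex that is not discarded, and let $N$ consist of the vertices $b$ in its subclass with $d(v,b)\le\gamma$. Apply Claim \ref{cl:count} to the one-vertex path $v$. All but $O(X)$ vertices of $N$ satisfy $d(v,b)+d(b,v)\le6\gamma$. No vertex with this property is in $Z_2$, since $v$ would have been discarded. Hence $|N|=O(X)$.

To prove (C), let $P$ be a canonical path of length at most $\rho$ that is not bridged. A bridged subpath would make $P$ bridged, so Claim \ref{cl:split} applies. Split $P$ according to the $O(\kappa\log n)$ functions of step 1. This does not depend on the grids, so w.h.p.\ every piece lies in a class.

Fix one grid of step 1. Let $N$ consist of the vertices $b$ that share their class with a vertex $x$ of $P$ such that $\min\{d(x,b),d(b,x)\}\le5\gamma$. By both forms of Claim \ref{cl:count}, with $r=5\gamma$, all but $O(\kappa X)$ vertices of $N$ would bridge $P$ if they were pivots. The vertices that would bridge $P$ avoid $Z_1$, so they number $O(\kappa X)$ too. Thus $|N|=O(\kappa X)$. Since $N$ does not depend on $Z_2$, it contains $O(\kappa\log n)$ vertices of $Z_2$.

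Over all grids of step 1, this gives $O(\kappa\log^2n)$ pivots. Refine the splitting of $P$ according to their functions from step 2. If a piece lies in the class $C$, the functions of all other pivots in $Z_2\cap C$ are equal to $5\gamma$ on it. So w.h.p.\ every piece lies in a subclass. No vertex of $P$ is discarded, as $P$ is not bridged. By Lemma \ref{lem:partition}, $P$ is $O(\kappa\log^3n\cdot\rho/\gamma)$-covered. This bound does not involve $K$, and we choose $K$ above it and above the numbers of functions used.

In each stage, the tables need $\Oh(\kappa^2)$ floods of $\Oh(\kappa)$ ticks, which run in parallel. Computing and preprocessing the cells takes $\Oh(R_0+R)$ rounds and $\Oh(B+F)$ words per vertex. The open bits are the samples, the grids, the shifts of Lemma \ref{lem:partition}, and the open bits used to preprocess the cells. Together they determine the ideal outputs, and (\ref{eq:stage}) holds for every sequence of injections.
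\end{proof}

\section{Faster Steps at the Cost of More Words}\label{sec:removal}

This section contains the main new idea. We show that after searching from $\tilde{O}(X/Y)$ pivots, a flood on $X$ vertices can advance as fast as one can solve instances on $Y$ vertices.

\begin{lemma}\label{lem:removal}
An $(X;B,F;R_0,R)$-scheme and a $(Y;B',F';R_0',R')$-scheme with $Y\le X$ yield an $(X;\,B+FX/Y,\,B'+F';\,R_0+R,\,R_0'+R')$-scheme.
\end{lemma}

We divide each step into \emph{phases} of length $\mu$. Choose $L=O(\log n)$ such that $2^L$ exceeds both the number of vertices and the number of phases. Put $A=13L\mu$ and $H=\Delta/\eps$, where $\mu$ is the largest power of two with $4A+10\mu\le\Delta$.

The preprocessing draws two independent $Y$-samples $Z_1$ and $Z_2$. For each $z$ in them, it computes public tables $f_z(v)\ge d(z,v)$ and $g_z(v)\ge d(v,z)$ with error at most $\mu$ for distances up to $2H$. Each table is one flood of $\Oh(1)$ steps in the first scheme, so the preprocessing has the stated cost.

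The open bits are $Z_1$ and the open bits of the first scheme. All other bits are hidden, \emph{including $Z_2$}. This matters because $Z_2$ will estimate the size of what a flood has left behind, and the flood must not be able to aim at it. We therefore define the output without reference to $Z_2$, and then compute that output exactly.

\subsection{The Ideal Flood}

The phase that covers the interval $[t,t+\mu)$ is defined as follows.
\begin{enumerate}
\item A vertex $v$ is \emph{due} at time $t$ if it is injected now. It is due at $\tau(u)+w(u,v)$ for every edge from a vertex $u$ timed in an earlier phase. It is also due at $m(z)+f_z(v)$ for every pivot $z$ marked in an earlier phase. A vertex without a time that is due before $t+\mu$ is a \emph{seed}. It starts at the later of $t$ and its earliest due time.
\item Every unmarked $z\in Z_1$ that has $g_z(s)\le A+2\mu$ for some seed $s$ is \emph{marked}, with $m(z)=t+A+3\mu$. From now on, a vertex $v$ is \emph{dead} if $f_z(v)\le A+\mu$ for some marked $z$.
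\item A path is \emph{legal} if it starts at a seed and its other vertices are neither dead nor timed in an earlier phase. Every vertex receives the earliest time at which a legal path arrives at it, if this is before $t+\mu$.
\end{enumerate}

\begin{claim}\label{cl:ideal}
The ideal flood has soundness and speed for every sequence of injections.
\end{claim}

\begin{proof}
Soundness follows by induction, since a pivot $z$ that is marked because of $s$ has $m(z)\ge\tau(s)+d(s,z)$.

Suppose that $d(u,v)\le H$ and $\tau(v)>\tau(u)+d(u,v)$. Let $x$ be the first vertex on a shortest path from $u$ to $v$ with $\tau(x)>\tau(u)+d(u,x)$, and let $x'$ be its predecessor. The time $t'=\tau(x')+w(x',x)$ is at most $\tau(u)+d(u,x)$. It cannot lie in a later phase than $\tau(x')$, because $x$ would then be due at $t'$ and have a time of at most $t'$. So it lies in the same phase, and $x$ must be dead in that phase.

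Hence there is a pivot $z$ with $m(z)\le t'+A+3\mu$ and $d(z,x)\le A+\mu$. As $d(z,v)\le2H$, we obtain
\[
\tau(v)\le m(z)+f_z(v)\le\tau(u)+d(u,v)+2A+5\mu\le\tau(u)+d(u,v)+\Delta/2.
\]
An edge longer than $H$ is crossed without delay. An arbitrary shortest path splits greedily into at most $1+d(u,v)/H$ pieces of length at most $H$. Each piece, together with the edge that follows it, is delayed by at most $\Delta$.
\end{proof}

\subsection{Legal Paths Lie in Graphs with Small Balls}

Number the phases $1,2,\dots$. Using the marks and the dead vertices of phase $j$, define the public functions
\[
\chi_j(v)=\min\big(\{A\}\cup\{g_z(v): z\in Z_1\text{ is unmarked}\}\big),\qquad
\psi_j(v)=1+\sum_{z\in Z_2\text{ not dead}}e^{-g_z(v)/\mu},
\]
and put $\chi_0=0$. The value $\chi_j(v)$ is non-decreasing in $j$. It tells how far from $v$ the pivots have already been used. The value $\psi_j(v)$ is a smoothed count of the surviving sampled descendants of $v$.

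The terms of $\psi_j(v)$ with $g_z(v)>A$ sum to at most $1$. If $d(u,v)\le\mu$ and $g_z(v)\le A$, then $g_z(u)\le g_z(v)+2\mu$. Consequently,
\begin{equation}\label{eq:mono}
d(u,v)\le\mu\quad\Longrightarrow\quad\chi_j(v)\ge\chi_j(u)-2\mu\ \text{ and }\ \psi_j(v)\le e^2\,\psi_j(u).
\end{equation}

The surroundings of different vertices are cleared at different times. We group these times dyadically, as in the logarithmic method of Bentley and Saxe \cite{BS80}. Let $j^-$ be $j$ with its lowest binary $1$ replaced by $0$. The \emph{chain} of $j$ consists of the at most $L$ positive numbers among $j,j^-,(j^-)^-,\dots$. For an integer $\ell\ge0$, define the \emph{band}
\[
U_{j,\ell}=\big\{v:\ v\text{ is not dead in phase }j,\ \ \chi_j(v)\ge\chi_{j^-}(v)+3\mu,\ \ e^{\ell}\le\psi_j(v)<e^{\ell+6}\big\}.
\]
For a fixed value of $j-j^-$, the intervals $(j^-,j]$ are disjoint. Since $\chi_j(v)\le A$, every vertex belongs to only $O(L^2)$ bands during the whole flood.

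The next claim shows that a band has small balls.

\begin{claim}\label{cl:balls}
W.h.p., every $u\in U_{j,\ell}$ has $O(Y)$ vertices $v\in U_{j,\ell}$ with $d(u,v)\le\mu$.
\end{claim}

\begin{proof}
Let $N$ be the set of these vertices. Suppose first that $\ell\le1$. The set of all vertices $v$ that are not dead and have $d(u,v)\le\mu$ is determined by the ideal flood, so it does not depend on $Z_2$. Each member of $Z_2$ in it contributes at least $e^{-2}$ to $\psi_j(u)<e^7$. It thus contains $O(1)$ members of $Z_2$, and so its size is $O(Y)$.

Now suppose that $\ell\ge2$. For any vertex $z$, consider the set
\[
I(u,z)=\{v: d(u,v)\le\mu\ \text{ and }\ d(v,z)\le A\},
\]
which depends only on the graph. Assume that it contains some $z'\in Z_1$. Then $g_{z'}(u)\le2\mu<\chi_j(u)$, so $z'$ is marked. Also $f_{z'}(z)\le A+\mu$, so $z$ is dead. Therefore $|I(u,z)|=O(Y)$ for every $z$ that is not dead.

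For $v\in N$, the terms of $\psi_j(v)$ with $g_z(v)\le A$ sum to at least $e^{\ell}-2\ge e^{\ell}/2$. Each such term has $v\in I(u,z)$ and is at most $e^2e^{-g_z(u)/\mu}$. Summing over $v\in N$ gives
\[
|N|\,e^{\ell}/2\ \le\ O(Y)\cdot e^2\psi_j(u)\ \le\ O(Y)\cdot e^{\ell+8}.\qedhere
\]
\end{proof}

We next show that a legal path moves between bands only a few times.

\begin{claim}\label{cl:bands}
Let $P$ be a legal path of length less than $\mu$ in phase $j$, without its first vertex. Then $P$ can be split into $\Oh(1)$ pieces, each of which lies in a band $U_{i,\ell}$ with $i$ in the chain of $j$.
\end{claim}

\begin{proof}
Let $s$ be the seed at which the path starts. If $v\in P$ and $z\in Z_1$ satisfy $g_z(v)<A$, then $g_z(s)\le A+2\mu$, and so $z$ is marked. Thus $\chi_j=A$ on $P$.

For each $i$ in the chain, split $P$ in two ways. In the first, start a new piece whenever $\chi_i$ exceeds its value at the start of the current piece by more than $3\mu$. In the second, start one whenever $\psi_i$ drops below $e^{-3}$ times its value at the start of the current piece. Each way creates $O(L)$ pieces. Take the common refinement of all these splittings. By (\ref{eq:mono}), on each resulting piece every $\chi_i$ varies by at most $5\mu$, and every $\psi_i$ varies by a factor of at most $e^5$.

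At the first vertex of a piece, the differences $\chi_i-\chi_{i^-}$ along the chain sum to $A=13L\mu$. One of them is therefore at least $13\mu$ there, and at least $3\mu$ on the whole piece. The vertices of the piece are not dead in phase $j$, and so they are not dead in phase $i$. Finally, the values of $\psi_i$ on the piece fit into one interval $[e^{\ell},e^{\ell+6})$.
\end{proof}

\subsection{The Protocol}

We now prove Lemma \ref{lem:removal} by implementing the ideal flood. We cannot afford to solve every cell in every phase. Auxiliary floods will tell us which of its vertices are about to be reached.

\begin{proof}
In phase $j$, which covers $[t,t+\mu)$, the seeds first announce their starting times. The marks, the dead vertices and the bands $U_{j,\ell}$ are then public. By Claim \ref{cl:balls}, we may apply Lemma \ref{lem:partition} to each of these bands, with the second scheme and $r=\mu$. We preprocess every resulting cell by the second scheme, \emph{with all lengths doubled}, for resolution $\mu$ and accuracy $1/4$. The \emph{current} cells are those built in the phases of the chain of $j$.

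For each vertex that the ideal flood times in this phase, fix a legal path that attains its time. These paths, and their pieces from Claim \ref{cl:bands}, do not depend on the shifts of Lemma \ref{lem:partition}. So w.h.p.\ each path, without its first vertex, is $J$-covered by current cells, for a fixed $J=\Oh(1)$.

We keep tentative times, initially the starting times of the seeds, and we record only values below $t+\mu$. Call a vertex \emph{eligible} if it is neither dead nor timed in an earlier phase. We perform $J$ iterations of the following.
\begin{itemize}
\item[--] Every eligible vertex relaxes its incoming edges from vertices with tentative times, and announces any improvement.
\item[--] Every current cell has $5J$ auxiliary floods, indexed by the iteration and by $j\bmod5$. We inject the vertices of the cell that have tentative times into the appropriate flood, and advance it by five steps. This flood is used in every fifth phase, so we can identify its clock with ours, and the injection takes place at time $t$.
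\item[--] In every current cell, let $S$ be the set of eligible vertices that have a time in this auxiliary flood. We apply Corollary \ref{cor:solver} to the graph induced by $S$, with the original lengths. The offsets are the tentative times, or $t+\mu$ where there is none. We record the improvements.
\end{itemize}

Every tentative time is the arrival time of a legal path. Conversely, consider one of the fixed paths, and assume that its first $i-1$ pieces have their correct times before iteration $i$. The relaxation gives the correct time to the first vertex of the $i$-th piece. This vertex is injected, and so by the speed of the auxiliary flood the whole piece has auxiliary times of at most $t+\frac54\cdot2\mu+\mu<t+5\mu$. The piece thus lies in $S$, and the exact computation gives it the correct times. After $J$ iterations, we have the ideal output of the phase.

A phase takes $\Oh(R_0'+R')$ rounds, and a step has $O(\log n)$ phases. It remains to count words. Every vertex is in $\Oh(1)$ cells during the whole flood. Building these cells and running their auxiliary floods therefore costs $\Oh(B'+F')$ words per vertex. A vertex makes announcements only in the phase in which it is timed.

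For the exact computations, suppose that an auxiliary flood gives $v$ the time $t'$ during the phase that starts at $t$, so that $t'<t+5\mu$. By soundness and the doubling of the lengths, some $s$ was injected at a time $t_s$ with $t_s+2d(s,v)\le t'$. This vertex had a tentative time, so $\tau(s)<t_s+\mu$. By Claim \ref{cl:ideal},
\[
\tau(v)\le\tau(s)+2d(s,v)+\Delta<t+6\mu+\Delta.
\]
Thus $v$ stops being eligible within $O(\log n)$ phases. It belongs to $\Oh(1)$ sets $S$ altogether, and each of them costs $\Oh(B'+F')$ words per vertex.
\end{proof}

\section{Shortest Paths for Networks of Large Diameter}\label{sec:final}

In this section we combine Lemmas \ref{lem:cut} and \ref{lem:removal}, first on the blackboard and then in the network.

\subsection{The Trade-off Between Rounds and Words}

For constants $\alpha,\beta,y\ge0$, say that $y$ is \emph{attainable} for $(\alpha,\beta)$ if for all constants $q\ge0$ and $\eta>0$ there is an
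\[
(n^{q+y};\ n^{q+\beta+\eta},\ n^{\beta+\eta};\ n^{\alpha+\eta},\ n^{\alpha+\eta})\text{-scheme}.
\]
The parameter $q$ allows one preprocessing to be shared by $n^q$ floods. If $y$ is attainable, then so is every smaller non-negative value.

\begin{claim}\label{cl:rec}
The value $2\alpha+\beta$ is attainable for $(\alpha,\beta)$. If $y$ is attainable for both $(\alpha,\beta-\lambda)$ and $(\alpha-a,\beta)$, where $a,\lambda\ge0$, then $y+2a+\lambda$ is attainable for $(\alpha,\beta)$.
\end{claim}

\begin{proof}
Apply Lemma \ref{lem:cut} a large constant number $m$ of times, with $\kappa=n^{a/m}$. This turns an $(X;B,F;R_0,R)$-scheme into an
\[
(n^{2a}X;\ B+n^{\eta}F,\ F;\ R_0+n^aR,\ n^aR)\text{-scheme}.
\]
Starting from the trivial scheme with $X=n^{q+\beta}$ and taking $a=\alpha$ proves the first statement.

For the second, use the hypothesis for $(\alpha,\beta-\lambda)$ with $q+\lambda$ in place of $q$. Use the hypothesis for $(\alpha-a,\beta)$ with $0$ in place of $q$. Lemma \ref{lem:removal}, with $X=n^{q+\lambda+y}$ and $Y=n^y$, combines them into an
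\[
(n^{q+\lambda+y};\ n^{q+\beta+\eta},\ n^{\beta+\eta};\ n^{\alpha+\eta},\ n^{\alpha-a+\eta})\text{-scheme}.
\]
Now apply the transformation above, and recall that $\eta$ is arbitrary.
\end{proof}

The next lemma solves this recurrence.

\begin{lemma}\label{lem:solve}
Every $y$ with $0\le y<(\sqrt{2\alpha}+\sqrt{\beta}\,)^2$ is attainable for $(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Fix $1/2<\theta<1$ and $g>0$, and let $\varphi(\alpha,\beta)=2\alpha+\beta+2\theta\sqrt{2\alpha\beta}$. It suffices to show that $\max\{0,\varphi-g\}$ is attainable at every point of a given box $[0,\alpha_0]\times[0,\beta_0]$.

If $2\sqrt{2\alpha\beta}\le g$, this follows from the first part of Claim \ref{cl:rec}. At all other points, $\alpha$ and $\beta$ are bounded below by a positive constant. Put $2a=h\sqrt{2\alpha}$ and $\lambda=h\sqrt{\beta}$. Here $h>0$ is a constant so small that, at all of these points, $\sqrt{\alpha-a}\ge(2\theta-1)\sqrt{\alpha}$ and $\sqrt{\beta-\lambda}\ge(2\theta-1)\sqrt{\beta}$. Then
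\[
\sqrt{2\alpha}-\sqrt{2\alpha-2a}\le\frac{h}{2\theta}\qquad\text{and}\qquad\sqrt{\beta}-\sqrt{\beta-\lambda}\le\frac{h}{2\theta}.
\]
It follows that both $\varphi(\alpha-a,\beta)$ and $\varphi(\alpha,\beta-\lambda)$ are at least $\varphi(\alpha,\beta)-2a-\lambda$. The second part of Claim \ref{cl:rec} thus reduces the statement at $(\alpha,\beta)$ to the statements at these two points. Each reduction decreases $\alpha+\beta$ by at least a positive constant, so the recursion has constant depth.
\end{proof}

Take $n=k$, and apply Lemma \ref{lem:solve} with $y=1$ and slightly smaller values of $\alpha$ and $\beta$. Corollary \ref{cor:solver} then gives the following.

\begin{corollary}\label{cor:board}
Let $\alpha,\beta>0$ be constants with $\sqrt{2\alpha}+\sqrt{\beta}>1$. In the blackboard model, exact SSSP in a directed graph on $k$ vertices with polynomially bounded non-negative integer lengths can be solved w.h.p.\ with $O(k^{\alpha})$ rounds and $O(k^{1+\beta})$ words.
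\end{corollary}

\subsection{The Broadcast CONGEST Algorithm}

The passage to the network uses the standard skeleton of \cite{UY91,Nan14}. We need Nanongkai's procedure for paths with few edges \cite{Nan14}; see \cite{FN18} for its use in directed graphs. Given $k$ sources and parameters $h$ and $\eps$, it considers every power of two $\ell$, rounds all lengths up to multiples of $\eps\ell/h$, and finds the rounded distances up to $3\ell$ from every source. For $\eps=\Theta(1/\log n)$, this takes $\tilde{O}(k+h+D)$ rounds of the Broadcast CONGEST model, w.h.p. The minimum over $\ell$ is a value $\tilde d(s,v)\ge d(s,v)$, known to $v$. It is at most $(1+\eps)d(s,v)$ if some shortest path from $s$ to $v$ has at most $h$ edges.

\begin{lemma}\label{lem:network}
Let $t\ge\max\{1/2,\delta\}$ and $t<1$ be constants such that
\begin{equation}\label{eq:cond}
\sqrt{2(t-\delta)}+\sqrt{2t-1}>\sqrt{1-t}.
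\end{equation}
For every $\eta>0$, exact SSSP can be solved w.h.p.\ in $O(n^{t+\eta})$ rounds of the Broadcast CONGEST model when $D\le n^{\delta}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:exact}, it is enough to compute $\eps$-estimates with $\eps=\Theta(1/\log n)$. Let $h=\lceil n^t\rceil$, and let the skeleton be an $h$-sample. It has $k=O(n^{1-t}\log n)$ vertices, and w.h.p.\ it meets every $h$ consecutive vertices of every canonical path.

Run Nanongkai's procedure from the skeleton in the graph and in its reverse. Both runs compute the same values, so both endpoints of a pair of skeleton vertices learn $\tilde d(s,s')$. We use these values as the lengths of a graph on the skeleton. Its offsets are the results of $h$ rounds of Bellman--Ford from the given offsets. We solve this instance exactly, and then run $h$ more rounds of Bellman--Ford in the original graph. The result lies between $d_o$ and $(1+\eps)d_o$, and so it is an $\eps$-estimate. Apart from the skeleton instance, this takes $\tilde{O}(n^t)$ rounds.

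Put $\alpha=t-\delta$ and $\beta=2t-1$. By (\ref{eq:cond}) and Lemma \ref{lem:solve}, some $y>1-t$ is attainable for $(\alpha,\beta)$. Corollary \ref{cor:solver} therefore solves the skeleton instance with $\Oh(n^{\alpha+\eta/2})$ blackboard rounds and $\Oh(kn^{\beta+\eta/2})$ words. A blackboard round with $M$ words is simulated in $O(M+D)$ rounds, by pipelining the words up and down a breadth-first search tree. Every vertex sends only one word per round, so the broadcast restriction is respected. The total is
\[
\Oh\big(kn^{\beta+\eta/2}+n^{\alpha+\eta/2}D\big)=\Oh(n^{t+\eta/2}).\qedhere
\]
\end{proof}

It remains to find the best $t$. The left side of (\ref{eq:cond}) increases with $t$, and the right side decreases. For $\delta\le1/4$ and for $\delta\ge2/3$, every $t>\max\{1/2,\delta\}$ works. In between, the two sides are equal at a unique $t$ between $\max\{1/2,\delta\}$ and $2/3$. Squaring twice gives
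\[
9t^2-(12+4\delta)t+4+4\delta^2=0.
\]
The larger root exceeds $2/3$, and the smaller one is $t(\delta)$. The previous exponent $(2+2\delta)/5$ solves $2(t-\delta)+(2t-1)=1-t$. Since $(\sqrt a+\sqrt b\,)^2>a+b$ for positive $a$ and $b$, it is strictly larger than $t(\delta)$ for $1/4<\delta<2/3$.

The network can learn $n$ and a $2$-approximation of $D$ in $O(D)$ rounds. As $t(\delta)$ is continuous, finitely many choices of parameters serve all diameters for a given $\eta$. If the exponent reaches $1$, we use Bellman--Ford. This proves our main result.

\begin{corollary}\label{cor:main}
For every fixed $\eta>0$, there is a randomized algorithm in the Broadcast CONGEST model that w.h.p.\ solves SSR and exact SSSP, for directed graphs with polynomially bounded non-negative integer lengths, in $O(n^{t(\delta)+\eta})$ rounds on networks of diameter $D=n^{\delta}$. In particular, $O(n^{5/9+\eta})$ rounds suffice whenever $D\le\sqrt{n}$.
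\end{corollary}

\begin{thebibliography}{99}

\bibitem{ABGS}
V.~Ashvinkumar, A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak.
Parallel reachability and shortest paths on non-sparse digraphs: near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.

\bibitem{Becker}
R.~Becker, A.~Karrenbauer, S.~Krinninger, and C.~Lenzen.
Near-optimal approximate shortest paths and transshipment in distributed and streaming models. In \emph{DISC}, 2017.

\bibitem{BS80}
J.~L. Bentley and J.~B. Saxe.
Decomposable searching problems I: static-to-dynamic transformation. \emph{Journal of Algorithms}, 1(4), 1980.

\bibitem{BS26}
G.~Bodwin and L.~Samborska.
On the communication complexity of shortcut set computation. arXiv:2611.08978, 2026.

\bibitem{CF23}
N.~Cao and J.~T. Fineman.
Parallel exact shortest paths in almost linear work and square root depth. In \emph{SODA}, 2023.

\bibitem{CFR20}
N.~Cao, J.~T. Fineman, and K.~Russell.
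Efficient construction of directed hopsets and parallel approximate shortest paths. In \emph{STOC}, 2020.

\bibitem{CFR21}
N.~Cao, J.~T. Fineman, and K.~Russell.
Brief announcement: an improved distributed approximate single source shortest paths algorithm. In \emph{PODC}, 2021.

\bibitem{CM19}
S.~Chechik and D.~Mukhtar.
Reachability and shortest paths in the Broadcast CONGEST model. In \emph{DISC}, 2019. arXiv:1910.05645.

\bibitem{CM20}
S.~Chechik and D.~Mukhtar.
Single-source shortest paths in the CONGEST model with improved bound. In \emph{PODC}, 2020.

\bibitem{DasSarma}
A.~Das Sarma, S.~Holzer, L.~Kor, A.~Korman, D.~Nanongkai, G.~Pandurangan, D.~Peleg, and R.~Wattenhofer.
Distributed verification and hardness of distributed approximation. In \emph{STOC}, 2011.

\bibitem{Elkin}
M.~Elkin.
Distributed exact shortest paths in sublinear time. In \emph{STOC}, 2017.

\bibitem{Fineman}
J.~T. Fineman.
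Nearly work-efficient parallel algorithm for digraph reachability. In \emph{STOC}, 2018.

\bibitem{FN18}
S.~Forster and D.~Nanongkai.
A faster distributed single-source shortest paths algorithm. In \emph{FOCS}, 2018.

\bibitem{GL18}
M.~Ghaffari and J.~Li.
Improved distributed algorithms for exact shortest paths. In \emph{STOC}, 2018.

\bibitem{GU15}
M.~Ghaffari and R.~Udwani.
Brief announcement: distributed single-source reachability. In \emph{PODC}, 2015.

\bibitem{HLMT}
G.~Hoppenworth, G.~Z. Li, S.~Mahabadi, and J.~Tarnawski.
Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

\bibitem{JLS19}
A.~Jambulapati, Y.~P. Liu, and A.~Sidford.
Parallel reachability in almost linear work and square root depth. In \emph{FOCS}, 2019.

\bibitem{KS97}
P.~N. Klein and S.~Subramanian.
A randomized parallel algorithm for single-source shortest paths. \emph{Journal of Algorithms}, 25(2), 1997.

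\bibitem{KP22}
S.~Kogan and M.~Parter.
New diameter-reducing shortcuts and directed hopsets: breaking the $O(\sqrt{n})$ barrier. In \emph{SODA}, 2022.

\bibitem{MPX}
G.~L. Miller, R.~Peng, and S.~C. Xu.
Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem{Nan14}
D.~Nanongkai.
Distributed approximation algorithms for weighted shortest paths. In \emph{STOC}, 2014.

\bibitem{Peleg}
D.~Peleg.
\emph{Distributed Computing: A Locality-Sensitive Approach}. SIAM, 2000.

\bibitem{RHMGZ}
V.~Rozho\v{n}, B.~Haeupler, A.~Martinsson, C.~Grunau, and G.~Zuzic.
Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. In \emph{STOC}, 2023. arXiv:2210.16351.

\bibitem{UY91}
J.~D. Ullman and M.~Yannakakis.
High-probability parallel transitive-closure algorithms. \emph{SIAM Journal on Computing}, 20(1), 1991.

\end{thebibliography}

\end{document}
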